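\documentclass[oneside,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\PP}{\mathbb P}
\newcommand{\kb}{\bar k}
\newcommand{\Ab}{\bar A}
\newcommand{\Kb}{\bar K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Values of Ternary Quadratic Forms]{Values of Ternary Quadratic Forms and the Davenport--Lewis Conjecture over Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Fq$ be a fixed, sufficiently large finite field of characteristic at least $5$. We prove the Davenport--Lewis conjecture over $\Fq((1/t))$ in the optimal range $d\ge3$: the gaps between the values of every irrational definite quadratic form on $\Fq[t]^d$ tend to zero. For Diophantine ternary forms of any signature we count the lattice points in thin shells with a power saving, uniformly in the centre and the level of the shell. For almost all ternary forms the count remains valid almost down to the mean spacing of the values. All these shells are thinner than square-root cancellation in theta sums can detect.
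\end{abstract}

\maketitle

\section{Introduction}

Let $Q$ be a non-degenerate real quadratic form in $d$ variables. The part of a shell $|Q[x-M]-N|<H$ inside a cube of size $T$ typically has volume of order $HT^{d-2}$. One would like to know when this volume approximates the number of lattice points in it, uniformly in $N$. For irrational $Q$ such an approximation implies that the gaps between the values of $Q$ tend to zero. Davenport and Lewis \cite{DL72} conjectured the latter for positive definite forms with $d\ge5$.

Their conjecture was proved by Bentkus and G\"otze \cite{BG99} for $d\ge9$ and by G\"otze \cite{Go04} for $d\ge5$. Elsner \cite{El07} carried G\"otze's method over to indefinite forms of block type, and Buterus, G\"otze, Hille and Margulis \cite{BGHM} treated all forms with $d\ge5$. These proofs bound the remainder by an integral of the absolute value of a theta sum. Such a sum has typical size $T^{d/2}$, which is smaller than $T^{d-2}$ only if $d\ge5$.

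The mean spacing of the values tends to zero as soon as $d\ge3$, so the natural limit of the problem is the ternary case. There one has to gain a factor $T^{1/2}$ beyond square-root cancellation. For indefinite forms and fixed $N$ this is achieved by unipotent dynamics, in the work of Margulis \cite{Ma89} and of Eskin, Margulis and Mozes \cite{EMM}. Lindenstrauss, Mohammadi, Wang and Yang \cite{LMWY} obtained a polynomial rate, with $|N|$ up to a small power of $T$. Definite forms have no unipotent symmetries, and for them $|N|$ is of order $T^2$. We know of no explicit irrational positive definite ternary form whose gaps have been shown to be bounded.

In this paper we solve the ternary problem with $\mathbb Z\subset\mathbb R$ replaced by $\Fq[t]\subset\Fq((1/t))$, where $q$ is large but fixed. The gaps tend to zero for \emph{every} irrational definite form in at least three variables (Theorem \ref{thDL}). For Diophantine ternary forms, definite or not, the lattice point remainder has a power saving uniformly in $M$ and $N$ (Theorem \ref{thcount}). For almost all ternary forms we reach the optimal gap exponent, up to an $\eps$ that depends on $q$ (Theorem \ref{thmetric}). We do not prove the real ternary conjecture. Our method needs a finite constant field, and it says nothing for small $q$ or in characteristic $2$ and $3$.

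Over $\Fq((1/t))$ the circle method has the same limitation as over $\mathbb R$; see \cite{Sp09,BB22} for diagonal inequalities. The Oppenheim conjecture for isotropic forms is due to Mohammadi \cite{Mo11}, and Han and Soffer Aranov \cite{HS26} gave a quantitative version for random forms. For a fixed \emph{rational} definite ternary form, Altu\u g and Tsimerman \cite{AT14} proved the analogue of Duke's theorem \cite{Du88}. We have found no earlier result on the gaps of irrational definite ternary forms in this setting.

The lattice points in a shell are the $\Fq$-points of a variety of large dimension. Bounding the high cohomology of such a variety by the dimension of a singular locus goes back to Hooley and Katz \cite{Ho91} and Skorobogatov \cite{Sk92}. Sawin \cite{Sa21} combined this with exponential bounds for Betti numbers to treat short intervals for fixed $q$, and we follow that pattern. Here the singular locus at infinity may have bounded codimension, and three further steps are needed. First, we compare the variety with a finite model of the shell itself, on which the orthogonal group acts, so that only transversality to the orbits matters. Secondly, we study the tangent spaces of the non-transversal locus. They satisfy a cubic identity, which shows that a large component comes from a rational approximation to $Q$ or from an exceptional null direction. Thirdly, Frobenius moves the exceptional directions of a definite form, so they contribute nothing to the trace. Forms very close to a rational form are treated separately with Waldspurger's formula, along the lines of \cite{CU05,ELMV}; see \cite{Sae} for a related use in positive characteristic.

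Section 2 contains the statements. Section 3 derives them from one geometric estimate. Section 4 supplies the lemmas from algebraic geometry, Diophantine approximation and automorphic forms.

\section{Results}

Let $k=\Fq$ have characteristic at least $5$, and put $A=k[t]$, $F=k(t)$, $K=k((1/t))$. We write $|x|=q^{\deg x}$ and use the maximum norm for vectors and matrices. Haar measure on $K^d$ is normalized by $\vol\{|x|<1\}=1$, so that $A^d$ has covolume one.

A form is an invertible symmetric matrix $Q$ over $K$, and $Q[x]=x\cdot Qx$. It is \emph{definite} if $Q[x]\ne0$ for all non-zero $x\in K^d$, which forces $d\le4$. It is \emph{irrational} if no non-zero multiple of $Q$ has entries in $F$.

\begin{theorem}\label{thDL}
There is an absolute constant $q_0$ with the following property. If $q\ge q_0$ and $Q$ is an irrational definite form in $d\ge3$ variables, then
\[
\min_{m\in A^d}|Q[m]-N|\longrightarrow0\qquad\text{as }|N|\to\infty,\quad N\in Q[K^d].
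\]
\end{theorem}

\begin{rem}\rm
The conclusion fails for rational forms, whose values are discrete. It also fails for $d=2$: there are then $O(X)$ values of size at most $X$, while $\{N\in Q[K^2]:|N|\le X\}$ has measure of order $X$.
\end{rem}

From now on $d=3$, unless stated otherwise. The letters $T=q^n$ and $H$ denote powers of $q$ with $T^{-1}\le H\le T$. Implied constants may depend on $Q$, $q$ and the parameters $\eps,\eta,\kappa$. For $N\in K$ and $M\in K^3$ with $|M|\le T$ put
\begin{gather*}
S(M,N)=\{x\in K^3:\ |x|\le T,\ |Q[x-M]-N|<H\},\\
\Delta(T,H)=\sup_{M,N}\bigl|\#(S(M,N)\cap A^3)-\vol S(M,N)\bigr|.
\end{gather*}
The gradient of $Q$ at $x_0$ has size of order $|x_0|$. Hence
\begin{equation}\label{vol}
\vol S(M,N)\gg HT\qquad\text{if }N=Q[x_0],\ |x_0|=T .
\end{equation}
For an indefinite form this covers all $N$ with $|N|\le c(Q)T^2$.

For a symmetric matrix $\Phi$ let $|\Phi\wedge Q|=\max|\Phi_{ij}Q_{kl}-\Phi_{kl}Q_{ij}|$. We say that $Q$ has \emph{type} $\kappa\ge1$ if
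\[
|\Phi\wedge Q|\gg|\Phi|^{-\kappa},\qquad \min\bigl(|Q[v]|,|Q^{-1}[v]|\bigr)\gg|v|^{-\kappa}
\]
for all non-zero $\Phi\in\Sym_3(A)$ and $v\in A^3$. The second condition is automatic for definite forms. By Liouville's inequality, the first holds if some ratio of two coefficients is algebraic of degree $\kappa+1$ over $F$. For example, if $c\in k$ is not a square, then $x^2-cy^2+\sqrt{t^2+1}\,z^2$ is definite of type $1$.

\begin{theorem}\label{thcount}
\emph{(1)} Let $\eps>0$ and $q\ge q_0(\eps)$. Every ternary form satisfies
\[
\Delta(T,H)\ll H^{3/4}\,T^{1+\eps}\qquad(1\le H\le T).
\]
\emph{(2)} Let $q\ge q_0(\kappa)$ and $\delta=10^{-4}\kappa^{-1}$. Every ternary form of type $\kappa$ satisfies
\[
\Delta(T,H)\ll T^{1-\delta}\qquad(T^{-1}\le H\le1).
\]
\end{theorem}

\begin{theorem}\label{thmetric}
Let $\eps>0$ and $q\ge q_0(\eps)$. Almost every ternary form satisfies
\[
\Delta(T,H)\ll(HT)^{3/4}\,T^{\eps}\qquad(T^{-1}\le H\le T).
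\]
\end{theorem}

\begin{corollary}\label{corgaps}
Let $q$ be sufficiently large in terms of $\eps$ and $\kappa$. Uniformly for $|M|\le T$ and $N=Q[x_0]$ with $|x_0|=T$,
\[
\min_{m\in A^3,\ |m|\le T}|Q[m-M]-N|\ll
\begin{cases}T^{\eps}&\text{for every }Q,\\ T^{-\delta}&\text{for }Q\text{ of type }\kappa,\\ T^{-1+\eps}&\text{for almost every }Q.\end{cases}
\]
\end{corollary}

The exponent $-1$ cannot be lowered, since $O(T^3)$ values are spread over a set of measure of order $T^2$. Theorems \ref{thDL} and \ref{thcount}(2) rest on the following alternative, which holds for all forms.

\begin{theorem}\label{thalt}
Let $0<\eta\le\frac12$ and $q\ge q_0(\eta)$, and let $Q$ be a ternary form. For every large $T$ at least one of the following holds.
\begin{itemize}
\item[(a)] $\Delta(T,H)\ll T^{1-\eta/5000}$ for all $T^{-1}\le H\le1$.
\item[(b)] Some non-zero $\Phi\in\Sym_3(A)$ has $|\Phi|\le T^\eta$ and $|\Phi\wedge Q|\le T^{-2+\eta}$.
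\item[(c)] Some non-zero $v\in A^3$ has $|v|\le T^\eta$ and $\min(|Q[v]|,|Q^{-1}[v]|)\le T^{-2+\eta}$.
\end{itemize}
\end{theorem}

The numerical exponents have not been optimized.

\section{Proofs}

We begin with the consequences of Theorem \ref{thalt}.

\begin{proof}[Proof of Theorem \ref{thDL}]
Let $d=3$, $N=Q[x_0]$ and $T=|x_0|$. Apply Theorem \ref{thalt} with $\eta=10^{-3}$. Case (c) is impossible for large $T$, since $Q$ and $Q^{-1}$ are definite. In case (a), \eqref{vol} gives an $m$ with $|Q[m]-N|\ll T^{-\eta/5000}$.

In case (b) we may take $\Phi$ primitive and write
\[
\lambda Q=\Phi+\Psi,\qquad\lambda\in K,\quad|\lambda|\asymp|\Phi|,\quad|\Psi|\ll T^{-2+\eta}.
\]
As $Q$ is irrational, $|\Phi|\to\infty$ with $T$. By Lemma \ref{local}, at least two admissible polynomials $\nu$ satisfy $|\nu-\Phi[x_0]|\le|\Phi|^{9/10}$. They have the same leading term and size $\gg T^2$. Two distinct constant multiples of squares with this property differ by $\gg T$. So we can choose $\nu$ which is not a constant times a square. Lemma \ref{duke} gives $m\in A^3$ with $\Phi[m]=\nu$ and $|m-x_0|\le T^{1-2\eta}$. Then
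\[
|\lambda|\,|Q[m]-N|=\bigl|\nu-\Phi[x_0]+\Psi[m]-\Psi[x_0]\bigr|\ll|\Phi|^{9/10}+T^{-\eta},
\]
and $|Q[m]-N|\ll|\Phi|^{-1/10}\to0$.

Let $d=4$. The set $Q[K^4]\setminus\{0\}$ is a finite union of square classes. Each of them is open, so it contains $Q[v]$ for some $v\in A^4$. Choose $w\in A^4$ with $Q[w]/Q[v]\notin F$. On a sublattice of rank three containing $v$ and $w$, the form is definite and irrational, and over $K$ it represents the whole class. The ternary case applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcount}\emph{(2)} and Corollary \ref{corgaps}]
If $Q$ has type $\kappa$ and $\eta=1/(2\kappa)$, then (b) and (c) fail for large $T$. This gives Theorem \ref{thcount}(2). The corollary follows by comparing Theorems \ref{thcount} and \ref{thmetric} with \eqref{vol}.
\end{proof}

We now pass to the algebraic closure $\kb$ of $k$. Put $\Ab=\kb[t]$ and $\Kb=\kb((1/t))$, again with $|x|=q^{\deg x}$. Frobenius acts on the coefficients. Vectors in $\Ab^3$ of bounded norm form an affine space over $\kb$. An inequality such as $|Q[m]|<H$ is a system of polynomial equations in the coefficients of $m$, and dividing $H$ by $q$ adds one equation. We call
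\[
\|V\|=q^{\dim V}\qquad(\|\emptyset\|=1)
\]
the \emph{size} of a constructible set $V$. We shall often use two elementary facts about vectors in $\Kb^3$:
\begin{gather}
x=\lambda y+e\ \text{ with }\ |e|\le|x\times y|/|y|,\quad\text{where }\lambda=x_i/y_i,\ |y_i|=|y|\neq0;\label{par}\\
|z|\,|x\times y|\le\max\bigl(|x|\,|z\times y|,\ |y|\,|z\times x|\bigr).\label{tri}
\end{gather}

Let $C_0$ be a large and $c_0$ a small constant, depending on $Q$. Consider non-zero $m,\xi\in\Ab^3$ with $|m|\le T$ and $|\xi|\le C_0T/H$, each up to $\kb^\times$. In this product of projective spaces define the closed sets
\begin{align*}
I&=\{(m,\xi):\ |Q[m]|<H,\ |\xi\times Qm|\le C_0\},\\
Z&=\{(m,\xi)\in I:\ m\cdot\xi=0,\ |\xi\times Qm|\le c_0\}.
\end{align*}
Let $\pr(m,\xi)=m$ and $\Sigma=\pr I$.

By an \emph{$s$-splitting} of a closed set $V$ we mean a finite covering $V\subset V_0\cup\bigcup_\tau V_\tau$ by closed sets with two properties. First, $V_0$ and the intersections $V_\tau\cap V_{\tau'}$ with $\tau\ne\tau'$ have dimension at most $s$. Secondly, Frobenius permutes the $V_\tau$ through a permutation of the indices $\tau$ without fixed points. The index set may be empty, so an $s$-splitting exists whenever $\dim V\le s$. Our geometric estimate is the following.

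\begin{theorem}\label{key}
If $\Sigma$ has an $s$-splitting with $s\ge0$, then
\[
\Delta(T,H)\ll T^{\eps_q}\bigl(q^s\max(HT,q^s)\bigr)^{1/2},\qquad\eps_q=24/\log_2q .
\]
\end{theorem}

\begin{proof}
We may assume $|N|\ll T^2$. Put $\rho=cH/T$, where $c<1$ is a small power of $q$, and regard
\[
E=\{x\in K^3:|x|\le T\}\big/\{|x|<\rho\}
\]
as an affine space over $k$. Its dimension is at most $9n+O(1)$. The condition $|Q[x]-N|<H$ is well defined on $E$. It cuts out a closed set $Y$ by at most $3n+O(1)$ quadratic equations. The points $m-M$, with $m\in A^3$ and $|m|\le T$, are distinct in $E$ and form an affine subspace $L$ of codimension $r$, where $q^r=\rho^{-3}$. Thus
\[
\#(S(M,N)\cap A^3)=\#(Y\cap L)(k),\qquad\vol S(M,N)=q^{-r}\#Y(k).
\]
Lemma \ref{dim} gives $q^{\dim Y-r}\ll HT$.

For a vector $u$ with $|u|\le c$ put $J_ux=Q^{-1}(u\times x)$. The Cayley transform $g_u=(1+J_u)(1-J_u)^{-1}$ preserves $Q$ and the norm. It therefore acts on $E$ and preserves $Y$. The action depends polynomially on finitely many coefficients of $u$. So we are in the situation of Lemma \ref{coh}. Let $\widehat\Sigma$ be the non-transversal set defined there, and let $\PP_\infty$ be the hyperplane at infinity.

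We claim that $\widehat\Sigma\cap\PP_\infty\subset\Sigma$. A point of this set is given by some $m\in\Ab^3$ with $|Q[m]|<H$ for which the map $u\mapsto J_um$ to the normal space of $L$ is not surjective. The linear forms on this normal space send $x$ to the coefficient of $t^{-1}$ in $\xi\cdot x$, where $\xi\in\Ab^3$ and $|\xi|<1/\rho$. Hence there is $\xi\ne0$ for which this coefficient of
\[
\xi\cdot J_um=u\cdot(m\times Q^{-1}\xi)
\]
vanishes for all $|u|\le c$. This gives $|m\times Q^{-1}\xi|\ll1$, so $(m,\xi)\in I$.

Let $\Sigma_0,\Sigma_\tau$ be the given splitting, and let $W$ be an irreducible component of $\widehat\Sigma$ of dimension at least $s+3$. All components of $W\cap\PP_\infty$ have dimension greater than $s$. By Lemma \ref{sections}(2), $W\cap\PP_\infty\subset\Sigma_\tau$ for a unique $\tau$. Two such components $W$ with different $\tau$ meet in dimension at most $s+1$. Let $\widehat\Sigma_0$ be the union of these intersections and of the components of dimension at most $s+2$. Every connected component of $\widehat\Sigma\setminus\widehat\Sigma_0$ belongs to one $\tau$, so none is stable under Frobenius. Lemma \ref{coh} now gives the theorem, since $4^{12n}=T^{\eps_q}$.
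\end{proof}

To apply the theorem we compare $\Sigma$ with $Z$. Let $W\subset\Sigma$ be closed and irreducible, and let $T_W$ be the maximum of $|m|$ on $W$. Choose a closed irreducible $\widetilde W\subset I$ with $\pr\widetilde W=W$. On a dense open part of $\widetilde W$ we have $|m|=T_W$. There \eqref{par} gives $\xi=\lambda Qm+e$ with $|e|\ll1/T_W$ and $|\lambda|\ll T/(HT_W)$. So $|m\cdot\xi|\ll T/T_W$ on this part, and hence on all of $\widetilde W$. Consequently
\begin{equation}\label{cut}
\widetilde W\cap Z\text{ is cut out in }\widetilde W\text{ by }\log_q(T/T_W)+O(1)\text{ bilinear equations.}
\end{equation}
Lemmas \ref{dim} and \ref{sections}(1) therefore give
\begin{equation}\label{two}
\|W\|\ll T_W\max(1,H),\qquad\|W\|\ll(T/T_W)\,\|\pr Z\|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thcount}\emph{(1)}]
By Lemma \ref{Z}(1), $\|\pr Z\|\ll T$. The geometric mean of the two bounds in \eqref{two} gives $\|\Sigma\|\ll H^{1/2}T$. Apply Theorem \ref{key}.
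\end{proof}

\begin{proof}[Proof of Theorem \ref{thmetric}]
Let $Q$ be as in Lemma \ref{metric}. Then $Z$ becomes empty after adding $3\eps n+O(1)$ bilinear equations, so $\|\pr Z\|\ll T^{3\eps}$. In the same way $\|W\|\ll1+HT_W^{1+\eps}$. With \eqref{two} we obtain
\[
\|W\|\ll T^{3\eps}\min(1+HT_W,\ T/T_W)\ll T^{3\eps}(HT)^{1/2}.
\]
Theorem \ref{key} gives $\Delta(T,H)\ll T^{3\eps+\eps_q}(HT)^{3/4}$. It remains to rename $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thalt}]
Suppose that (b) and (c) fail, and let $H\le1$ and $\theta=\eta/600$. By Lemma \ref{Z}(2), $\pr Z$ has an $s_0$-splitting $Z_0,Z_\tau$ with $s_0=(1-\theta)n+O(1)$. Put $s=\lceil(1-\theta/4)n\rceil$.

Let $W$ be an irreducible component of $\Sigma$ of dimension greater than $s$. By \eqref{two}, $T_W\gg T^{1-\theta/4}$. So the number of equations in \eqref{cut} is at most $r=\theta n/4+O(1)$, and $s\ge s_0+2r+2$ for large $T$. Both parts of Lemma \ref{sections}, applied to $\pr:\widetilde W\to W$, give an index $\tau$ such that
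\begin{equation}\label{attach}
\dim(W'\cap Z_\tau)\ge\dim W'-r
\end{equation}
for every closed irreducible $W'\subset W$ of dimension greater than $s_0+r$. We then say that $W$ is attached to $\tau$.

Suppose that $W_1$ and $W_2$ are attached to $\tau_1\ne\tau_2$, and that $\dim(W_1\cap W_2)>s$. Two applications of \eqref{attach} give $\dim(Z_{\tau_1}\cap Z_{\tau_2})>s-2r>s_0$, which is impossible. In particular each $W$ is attached to exactly one index. Let $\Sigma_\tau$ be the union of the components attached to $\tau$, and let $\Sigma_0$ be the union of those of dimension at most $s$. Since \eqref{attach} is compatible with Frobenius, this is an $s$-splitting of $\Sigma$. Theorem \ref{key} gives $\Delta(T,H)\ll T^{1-\eta/4800+\eps_q}$, which is (a) for large $q$.
\end{proof}

\section{Lemmas}

We start with the geometric tools. Let $E$ be a finite-dimensional vector space over $k$, and let $Y\subset E$ be defined by $l$ equations of degree at most two. Let $L\subset E$ be an affine subspace of codimension $r$ defined over $k$, and let $\PP_L\subset\PP$ be the projective completions of $L$ and $E$. Let $u\mapsto g_u$ be a morphism over $k$ from an affine space $U$ to $\mathrm{GL}(E)$, with $g_0=1$ and $g_uY=Y$. We denote by $\widehat\Sigma$ the closed set of those $x\in\PP_L\cap\overline Y$ for which the map $U\times\PP_L\to\PP$, $(u,y)\mapsto g_uy$, is not smooth at $(0,x)$.

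\begin{lemma}\label{coh}
Let $\widehat\Sigma_0\subset\widehat\Sigma$ be closed, stable under Frobenius and of dimension at most $s$, where $s\ge0$. Assume that no connected component of $\widehat\Sigma\setminus\widehat\Sigma_0$ over $\kb$ is stable under Frobenius. Put $e=\max(s,\dim Y-r)$. Then
\[
\bigl|\#(Y\cap L)(k)-q^{-r}\#Y(k)\bigr|\le6\cdot4^{\dim E+l}\,q^{(e+s+2)/2}.
\]
\end{lemma}

\begin{proof}
Cohomology is $\ell$-adic and taken over $\kb$. Put $X=Y\cap L$ and let $\iota:\PP_L\to\PP$ be the inclusion. Let $\mathcal K$ be the constant sheaf on $Y$, extended by zero to $\PP$. Put $\mathcal G=\iota^!\mathcal K(r)[2r]$, and let $\mathcal C$ be the cone of the canonical map $\iota^*\mathcal K\to\mathcal G$.

The complex $\mathcal C$ is supported on $\widehat\Sigma$. It clearly vanishes outside $\overline Y$. The pullbacks of $\mathcal K$ to $U\times\PP$ by the projection and by the smooth map $(u,y)\mapsto g_uy$ coincide. If $x\in(\PP_L\cap\overline Y)\setminus\widehat\Sigma$, the second map makes $U\times\PP_L\subset U\times\PP$ a smooth pair over $\PP$ near $(0,x)$. Relative purity \cite[XVI, 3.7]{SGA4} says that the canonical map is an isomorphism for such a pair and any sheaf pulled back from the base. By smooth base change along the projection, $\mathcal C_x=0$.

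The set $\PP\setminus\PP_L$ is covered by $r$ complements of hyperplanes. We apply Artin's vanishing theorem \cite[4.1]{BBD} to this affine covering, both globally and relative to $\PP$. Globally it shows that $H^i(\PP\setminus\PP_L,\mathcal K)=0$ for $i\ge\dim Y+r$. Hence
\begin{equation}\label{gysin}
H^i(\PP_L,\mathcal G)\cong H_c^{i+2r}(Y)(r)\qquad(i>e).
\end{equation}
In the relative form it shows that $\iota^!\mathcal K[\dim Y]\in{}^pD^{\le r}$, so $\mathcal G[e]\in{}^pD^{\le0}$. This means that the support of $\mathcal H^{e-j}\mathcal G$ has dimension at most $j$. It follows that $H^i(\widehat\Sigma_0,\mathcal G)=0$ for $i>e+s$. Also $H^i(\widehat\Sigma_0,\iota^*\mathcal K)=0$ for $i>2s$. Therefore $H^i(\widehat\Sigma_0,\mathcal C)=0$ for $i>e+s$, and
\[
H^i(\PP_L,\mathcal C)\cong H^i_c(\widehat\Sigma\setminus\widehat\Sigma_0,\mathcal C)\qquad(i\ge i_0:=e+s+2).
\]
The right side is a direct sum over connected components, none of which is fixed by Frobenius. So Frobenius has trace zero on each of these groups.

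Now use the long exact sequence of the cone from degree $i_0$ on, together with \eqref{gysin} and the trace formula. The difference $\#X(k)-q^{-r}\#Y(k)$ becomes a signed sum of traces on the groups $H^i_c(X)$ and $H_c^{i+2r}(Y)(r)$ with $i<i_0$, and on a subspace of $H^{i_0}_c(X)$. By Deligne \cite{De80}, all these eigenvalues have modulus at most $q^{i_0/2}$. By Katz \cite[Theorem 12]{Ka01}, the compactly supported Betti numbers of a subvariety of $\mathbb A^j$ defined by $l$ equations of degree at most two have sum at most $3\cdot4^{j+l}$.
\end{proof}

\begin{lemma}\label{sections}
Let $f$ be a morphism from an irreducible projective variety $W$ to a projective space. Let $V\subset W$ be the zero set of $r$ sections of a very ample line bundle.
\begin{itemize}
\item[(1)] If $W'\subset f(W)$ is closed and irreducible of dimension at least $r$, then $\dim(W'\cap f(V))\ge\dim W'-r$.
\item[(2)] Let $\dim f(W)\ge s+r+2$. Suppose that $f(V)\subset V_0\cup\bigcup_\tau V_\tau$, with finitely many closed sets such that $V_0$ and the intersections $V_\tau\cap V_{\tau'}$, $\tau\ne\tau'$, have dimension at most $s$. Then one $V_\tau$ contains all components of $f(V)$ of dimension greater than $s$.
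\end{itemize}
\end{lemma}

\begin{proof}
(1) For a linear space $\Lambda$ of codimension $\dim W'-r$, the set $f^{-1}(W'\cap\Lambda)$ has dimension at least $r$, so it meets $V$. Thus $W'\cap f(V)$ meets every such $\Lambda$.

(2) A general $\Lambda$ of codimension $s+1$ misses $V_0$ and the intersections. By Bertini's theorem $f^{-1}(\Lambda)$ is irreducible, of dimension at least $r+1$. Its intersection with $r$ hyperplanes is therefore non-empty and connected. Both facts hold in every characteristic \cite[\S\S6--7]{Jo83}. So $f(V)\cap\Lambda$ lies in just one of the disjoint sets $V_\tau\cap\Lambda$. Every component of $f(V)$ of dimension greater than $s$ meets $\Lambda$ and lies in some $V_{\tau'}$. Hence $\tau'=\tau$.
\end{proof}

Every element of $\Kb$ of even degree is a square. So $Q$ is isotropic over $\Kb$, and after a fixed linear change of variables
\begin{equation}\label{normal}
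Q[x]=\mathrm{const}\cdot(x_1x_3-x_2^2).
\end{equation}

\begin{lemma}\label{dim}
For $P\ge1$ the set $\{m\in\Ab^3:|m|\le P,\ |Q[m]|<H\}$ has size $\ll P\max(1,H)$. The set $Y$ in the proof of Theorem \ref{key} has size $\ll HT\rho^{-3}$.
\end{lemma}

\begin{proof}
In the coordinates \eqref{normal} put $f(x)=x_3-tx_1$. Since $tx_1^2-x_2^2$ is anisotropic over $\Kb$,
\[
|x|\ll|Q[x]|^{1/2}+|f(x)|.
\]
The first set is a cone. Requiring $|f(m)|$ and $|Q[m]|$ to be less than a small constant adds $\log_q(P\max(1,H))+O(1)$ homogeneous equations and leaves only $m=0$. This proves the first bound.

The dimension of $Y$ is at most that of the cone $\{x\in E:|Q[x]|<H\}$. On this cone we impose $|f(x)|\ll\rho$, which takes $\log_q(T/\rho)+O(1)$ linear equations. The remaining points have $|x|\ll H^{1/2}$ and $|f(x)|\ll\rho$, so they form a set of size $\ll H\rho^{-2}$.
\end{proof}

We turn to the structure of $Z$. Let $\cP(P,\Xi)$ be the locally closed set of pairs of \emph{primitive} vectors $m,\xi\in\Ab^3$ with
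\[
|m|=P,\qquad|\xi|=\Xi,\qquad m\cdot\xi=0,\qquad|\xi\times Qm|\le c_0 .
\]
By \eqref{par} such a pair satisfies
\begin{equation}\label{lambda}
\xi=\lambda Qm+e,\qquad|e|\ll c_0/P,\qquad|\lambda|\asymp\Xi/P,\qquad\lambda Q[m]=O(c_0).
\end{equation}
In estimates where $c_0$ is displayed, the implied constants do not depend on it. We fix $c_0$ so small that all quantities written as $O(c_0)$ below have absolute value less than one. If such a quantity is a polynomial, it vanishes.

\begin{lemma}\label{tangent}
Let $(u,w)$ run through the Zariski tangent space at $(m,\xi)$ of a subvariety of $\cP(P,\Xi)$. Then
\[
m\times u=a\xi,\qquad\xi\times w=bm
\]
with $a,b\in\Ab$ depending $\kb$-linearly on $(u,w)$, and the following holds.
\begin{itemize}
\item[(1)] $|a|\le P^2/\Xi$ and $|b|\le\Xi^2/P$. The kernel of $(a,b)$ has dimension at most two.
\item[(2)] If $b=0$ then $|a|\ll P/\Xi^2$. If $a=0$ then $|b|\ll\Xi/P^2$.
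\item[(3)] All pairs $(a,b)$ at the given point are proportional, and
\[
|ab-a^2\lambda^3\det Q|<1 .
\]
\item[(4)] The set of first components $m$ of $\cP(P,\Xi)$ has size
\[
\ll\min\bigl(1+P^2/\Xi,\ 1+\Xi^2/P+P/\Xi^2\bigr)\ll P .
\]
\end{itemize}
\end{lemma}

\begin{proof}
A tangent vector consists of $u,w\in\Ab^3$ with $|u|\le P$, $|w|\le\Xi$ and
\[
\xi\cdot u+w\cdot m=0,\qquad|w\times Qm+\xi\times Qu|\le c_0 .
\]
By \eqref{lambda} the last condition gives $(w-\lambda Qu)\times Qm=O(c_0)$. So
\begin{equation}\label{w}
w=\lambda Qu+\mu Qm+O(c_0/P),\qquad|\mu|\ll|\lambda| .
\end{equation}
Both $\xi\cdot u$ and $w\cdot m$ therefore equal $\lambda\,m\cdot Qu+O(c_0)$. Their sum is zero, so
\begin{equation}\label{orth}
\lambda\,m\cdot Qu=O(c_0),\qquad\xi\cdot u=w\cdot m=0 .
\end{equation}
Since $m$ and $\xi$ are primitive, this gives the existence of $a$ and $b$. Part (1) follows, because $a=0$ means $u\in\kb m$ and $b=0$ means $w\in\kb\xi$.

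If $b=0$, then $|\xi\times Qu|\le c_0$, and \eqref{tri} with $z=Q^{-1}\xi$ gives $\Xi|m\times u|\ll P$. If $a=0$, then $|w\times Qm|\le c_0$, and \eqref{tri} with $z=Qm$ gives $P|\xi\times w|\ll\Xi$. This proves (2).

For two tangent vectors, expanding $(\xi\times w_1)\times u_2$ and using \eqref{w} and \eqref{orth} gives
\begin{equation}\label{sym}
-b_1a_2=w_1\cdot u_2=\lambda\,u_1\cdot Qu_2+O(c_0).
\end{equation}
The main term is symmetric, so $b_1a_2=b_2a_1$. Next,
\[
Qm\times Qu=(\det Q)\,Q^{-1}(m\times u)=a\det Q\,(\lambda m+Q^{-1}e).
\]
Taking the cross product with $u$ and inserting $\xi=\lambda Qm+e$, we find
\[
\bigl(Q[u]+a^2\lambda^2\det Q\bigr)Qm=(m\cdot Qu)\,Qu+\det Q\,\bigl(a\,u\times Q^{-1}e-a^2\lambda e\bigr).
\]
As $|a|\ll P/|\lambda|$, the right side is $\ll c_0P/|\lambda|$. So $\lambda Q[u]=-a^2\lambda^3\det Q+O(c_0)$, and \eqref{sym} yields (3).

The dimension of a variety is at most that of its tangent spaces. If some $b$ is non-zero, then $b$ determines $a$ by (3), and the tangent space has size $\ll\Xi^2/P$. Otherwise it has size $\ll1+P/\Xi^2$ by (2). This is the second bound in (4).

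For the first, take a variety consisting of first components $m$. On it $|Q[m]|\ll c_0P/\Xi$. So a tangent vector $u$ at $m$ satisfies $\lambda\,m\cdot Qu=O(c_0)$, where $\xi$ is any partner of $m$. As before $\xi\cdot u=0$, and $m\times u=a\xi$ with $|a|\le P^2/\Xi$. Finally, the first bound is $\ll P$ if $\Xi\ge P$, and the second is $\ll P$ if $\Xi\le P$.
\end{proof}

The next lemma says that a family of almost maximal size comes from a rational conic of small height.

\begin{lemma}\label{conic}
Let $R$ be large, $P\ge R^{20}$ and $R^{-1}\ll\Xi/P\ll R$. Let $\cF\subset\cP(P,\Xi)$ be an irreducible subvariety with $\|\cF\|\ge P/R$. Then there are a non-zero $\Phi\in\Sym_3(\Ab)$ with $|\Phi|\ll R^{22}$ and five points $(m_i,\xi_i)\in\cF$ with
\[
\Phi[m_i]=0,\qquad|m_i\times m_j|\ge R^{-12}P^2\quad(i\ne j).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{tangent}(2), $a$ and $b$ now vanish together. So at any point of an irreducible subvariety of $\cF$ of large size $\gg S$, the values of $a$ form a $\kb$-space of size $\gg S$, and so do those of $b$. With Lemma \ref{tangent}(1) this gives
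\begin{equation}\label{ab}
\max|a|\gg S,\quad\max|b|\gg S,\quad|\gcd\{a\}|\ll\frac{P^2}{\Xi S},\quad|\gcd\{b\}|\ll\frac{\Xi^2}{PS}.
\end{equation}
We shall also use repeatedly that a $\kb$-linear condition which holds on a variety holds for its tangent vectors.

\emph{Step 1: fixing $\lambda$.} Take $S=P/R$, and write $b/a=b_0/a_0$ in lowest terms. By \eqref{ab} and Lemma \ref{tangent}(3),
\[
|a_0|\ll R^2,\qquad|b_0|\ll R^3,\qquad|\lambda^3\det Q-b_0/a_0|\ll R^2/P^2 .
\]
Let $\lambda_0$ be $\lambda$ with the terms of absolute value at most $c_0/P^2$ removed. It is a regular map on a dense open part of $\cF$, and it satisfies the same inequality. The characteristic is not $3$ and $|\lambda|\gg1/R$. So for given $a_0,b_0$ this inequality confines $\lambda_0$ to three balls of radius $\ll R^4/P^2$. The image of $\lambda_0$ thus has size $\ll R^{2+3+4}$. Some fibre contains an irreducible variety $\cF'$ of size $\gg S$, where from now on $S=P/R^{10}$. On $\cF'$,
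\begin{equation}\label{fixed}
|\xi-\lambda_0Qm|\ll c_0/P .
\end{equation}

\emph{Step 2: a rational matrix.} By \eqref{fixed}, any two points of $\cF'$ satisfy $\xi_1\cdot m_2=\xi_2\cdot m_1$. The vectors $m$ span $\kb(t)^3$. Indeed, if they all lay in one plane, so would all $u$. Then $a\xi=m\times u$ would be normal to this plane at every point. So $w$ would be normal to it too, and $b=0$, contrary to \eqref{ab}. Hence there is a symmetric matrix $\Phi_1$ over $\kb(t)$ with $\xi=\Phi_1m$ on $\cF'$. In particular $\Phi_1[m]=0$ and $w=\Phi_1u$.

\emph{Step 3: its denominator.} Let $D$ be the least common denominator of $\Phi_1$. By the Chinese remainder theorem there is $y\in\Ab^3$ such that $z=D\Phi_1y$ is primitive modulo $D$. Then $z\cdot m\equiv z\cdot u\equiv0\pmod D$. We use the identity
\begin{equation}\label{triple}
a\,(z\times\xi)=z\times(m\times u)=(z\cdot u)\,m-(z\cdot m)\,u .
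\end{equation}
With \eqref{ab} it shows that at every point $z\times\xi\equiv0$ modulo a divisor $D_1$ of $D$ with $|D/D_1|\ll P^2/(\Xi S)$. There are finitely many monic divisors and $\cF'$ is irreducible, so one $D_1$ serves for all of $\cF'$. Then also $z\times w\equiv0\pmod{D_1}$. Hence $\xi\times w\equiv0\pmod{D_1}$, and $D_1$ divides every $b$. By \eqref{ab}, $|D|\ll P\Xi/S^2\ll R^{21}$.

\emph{Step 4: its norm.} Now let $z$ be a row of $\lambda_0Q-\Phi_1$. By \eqref{fixed}, $|z\cdot m|$ and $|z\cdot u|$ are $\ll1/P$. So \eqref{triple} and \eqref{ab} give $|z\times\xi|\ll1/S$ on $\cF'$, whence $|z\times w|\ll1/S$. By \eqref{tri}, $|z||b|P\ll\Xi/S$, and therefore $|z|\ll\Xi/P$. Thus $|\Phi_1|\ll R$, and $\Phi=D\Phi_1$ has norm $\ll R^{22}$.

\emph{Step 5: five points.} Fix $m_1$ with $|m_1|=P$. On the subset of $\cF'$ where $|m\times m_1|<R^{-12}P^2$, tangent vectors satisfy the same inequality. By \eqref{tri} they have $|a|\ll R^{-11}P$. So this subset has size $\ll S/R$, and it is a proper closed subset of $\cF'$. The five points can now be chosen one after another.
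\end{proof}

\begin{lemma}\label{five}
Let $x_1,\dots,x_5\in\Kb^3\setminus\{0\}$ satisfy $|x_i\times x_j|\ge\sigma|x_i||x_j|$ for $i\ne j$ and $|Q[x_i]|\le\beta|x_i|^2$, where $\beta/\sigma$ is sufficiently small. If a symmetric matrix $\Phi$ has $\Phi[x_i]=0$ for all $i$, then $|\Phi-\lambda Q|\ll|\Phi|\beta\sigma^{-4}$ for some $\lambda\in\Kb$.
\end{lemma}

\begin{proof}
Use the coordinates \eqref{normal}. By Hensel's lemma, a suitable multiple of $x_i$ is within $O(\beta)$ of a vector $(u_i^2,u_iv_i,v_i^2)$ with $\max(|u_i|,|v_i|)=1$, and $|u_iv_j-u_jv_i|\gg\sigma$. The binary quartic $\Phi[(u^2,uv,v^2)]$ is $\ll|\Phi|\beta$ at these five points. By Lagrange interpolation its coefficients are $\ll|\Phi|\beta\sigma^{-4}$. The linear map sending $\Phi$ to this quartic has kernel $\Kb Q$.
\end{proof}

\begin{lemma}\label{Z}
\emph{(1)} For every form, $\|\pr Z\|\ll T$.

\emph{(2)} Let $H\le1$ and $0<\eta\le\frac12$, let $T$ be large, and suppose that \emph{(b)} and \emph{(c)} of Theorem \ref{thalt} fail. Then $\pr Z$ has an $s_0$-splitting with $q^{s_0}\asymp T/R$, where $R=T^{\eta/600}$.
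\end{lemma}

\begin{proof}
For $(m,\xi)\in Z$ write $m=gm_0$ and $\xi=g'\xi_0$ with $m_0,\xi_0$ primitive. We divide $Z$ into finitely many strata by fixing $G=|g|$, $P=|m_0|$ and $\Xi=|\xi_0|$. Then $GP\le T$ and $(m_0,\xi_0)\in\cP(P,\Xi)$. Let $B$ be the size of the set of $m_0$ occurring in a stratum. The projection of the stratum has size $\ll GB$, and $B\ll P$ by Lemma \ref{tangent}(4). This proves (1).

For (2), note that the inequalities in (b) are linear equations over $k$ in the coefficients of $\Phi$. So they have no non-zero solution in $\Sym_3(\Ab)$ either.

Call a primitive $v\in\Ab^3$ \emph{exceptional} for $Q$ if $|v|\le R^{20}$ and $|Q[v]|\le R^3T^{-2}|v|^2$. Up to scalars there are at most four such vectors. Given five, Cramer's rule provides a non-zero $\Phi$ vanishing at them with $|\Phi|\le R^{200}$. Lemma \ref{five} with $\sigma=R^{-40}$ gives $|\Phi\wedge Q|\ll|\Phi|R^{163}T^{-2}$, which is (b). Likewise there are at most four exceptional vectors for $Q^{-1}$. Otherwise the adjugate $\Phi'$ of the resulting matrix is non-zero, with $|\Phi'|\le R^{400}$ and $|\Phi'\wedge Q|\ll R^{563}T^{-2}$.

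Consider the lines $\Kb v$ with $v$ exceptional for $Q$, and the lines $\Kb Q^{-1}v$ with $v$ exceptional for $Q^{-1}$. The distance $|x\times y|/(|x||y|)$ between lines is ultrametric by \eqref{tri}. Put two of our lines in the same class $\tau$ if their distance is at most $T^{-1/2}$. Distinct lines of the same kind have distance $\gg R^{-40}$, so a class contains at most one of each kind. If Frobenius fixed a class, it would therefore fix an exceptional vector up to a scalar. A multiple of that vector would lie in $A^3$, which is (c). So no class is fixed.

Let $Z_\tau$ be the set of $m$ with $|m|\le T$ that lie within a large constant distance of a line in $\tau$. For $\tau\ne\tau'$, the points of $Z_\tau\cap Z_{\tau'}$ have $|m|\ll T^{1/2}$ and lie at bounded distance from one of finitely many lines. So the intersection has size $\ll T^{1/2}$. Let $Z_0$ be the closure of the projections of the strata with $GB\le T/R$. It remains to show that every other stratum projects into $\bigcup Z_\tau$.

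On such a stratum $B>P/R$ and $|m|=GP\gg T/R$. Since $|Q[m]|<1$,
\begin{equation}\label{null}
|Q[m_0]|\ll R^2T^{-2}P^2 .
\end{equation}
If $P\le R^{20}$, then $m_0$ is exceptional for $Q$, and we are done.

Next write $\xi_0=\lambda Qm+e$ with $|e|\ll1/|m|$ and $|\lambda|\ll\Xi/|m|$. From $\xi_0\cdot m=0$ we get
\[
|Q^{-1}[\xi_0]|=\bigl|Q^{-1}[e]-\lambda^2Q[m]\bigr|\ll R^2T^{-2}\Xi^2 .
\]
If $\Xi\le R^{20}$, then $\xi_0$ is exceptional for $Q^{-1}$, and $m$ lies at bounded distance from $\Kb Q^{-1}\xi_0$.

Finally suppose that $P,\Xi>R^{20}$. Then $B>P/R$ and Lemma \ref{tangent}(4) give $R^{-1}\ll\Xi/P\ll R$. Apply Lemma \ref{conic} to the pairs $(m_0,\xi_0)$, and then Lemma \ref{five} with \eqref{null} and $\sigma=R^{-12}$. We obtain $|\Phi|\ll R^{22}$ and $|\Phi\wedge Q|\ll R^{72}T^{-2}$. This is (b), so the last case does not occur.
\end{proof}

The metric input for Theorem \ref{thmetric} is a Borel--Cantelli argument, which has to cover vectors with coefficients in $\kb$.

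\begin{lemma}\label{metric}
Let $0<\eps<1$ and $q\ge q_0(\eps)$. For almost every $Q$ and all large $T$, neither of the systems
\begin{gather*}
|m|\le T,\quad|Q[m]|<T^{-1-\eps};\\
|m|,|\xi|\le T^3,\quad m\cdot\xi=0,\quad|\xi\times Qm|<T^{-\eps}
\end{gather*}
has a solution in non-zero vectors of $\Ab^3$.
\end{lemma}

\begin{proof}
Restrict $Q$ to a fixed ball about zero. The systems depend only on $Q$ modulo matrices of norm less than $T^{-7}$. These classes are the $k$-points of an affine space $\mathcal Q$ of dimension $O(n)$.

For fixed $m$ with $|m|=P$, the linear map $Q\mapsto Qm$ sends the ball onto a ball of radius of order $P$. So the first system defines a subspace of $\mathcal Q$ of size $\ll\|\mathcal Q\|P^{-2}T^{-1-\eps}$, while the vectors $m$ form a set of size $\ll P^3$. For fixed $m,\xi$ with $|\xi|=\Xi$, the second system defines a subspace of size $\ll\|\mathcal Q\|(P\Xi T^\eps)^{-2}$.

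The orthogonal pairs with norms $P,\Xi$ form a set of size $\ll(P\Xi)^2$. To see this, assume $P\le\Xi$ and write $m=gm_0$ with $m_0$ primitive. The lattice $m_0^\perp$ has a reduced basis whose lengths have product $|m_0|$. So the size is $\ll\max_g|g|\,|m_0|^3\cdot\Xi^2/|m_0|\le(P\Xi)^2$.

For either system, therefore, the set of all solutions, with $Q$ as a variable, has size $\ll\|\mathcal Q\|T^{-\eps}$. It is open in a set defined by equations of degree at most three in $O(n)$ variables. By B\'ezout's theorem, the components of the closure of its image in $\mathcal Q$ have total degree at most $3^{O(n)}$. An affine variety of dimension $j$ and degree $D$ has at most $Dq^j$ points over $k$. The set of $Q$ admitting a solution thus has measure $\ll3^{O(n)}q^{-\eps n}$, with an absolute constant in the exponent. This is summable for large $q$.
\end{proof}

It remains to treat forms close to a rational one. Let $\Phi\in\Sym_3(A)$ be primitive with $D=\det\Phi\ne0$. Call $\nu\in A$ \emph{admissible} if it is coprime to $D$ and is a value of $\Phi$ modulo each prime factor of $D$.

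\begin{lemma}\label{local}
If $q\ge3^{60}$ and $|\Phi|$ is large, then every ball in $K$ of radius $|\Phi|^{9/10}$ contains at least two admissible polynomials.
\end{lemma}

\begin{proof}
Let $\omega$ be the number of primes $p\mid D$, so that $3^\omega\le|\Phi|^{1/20}$. Let $D_1$ be the product of those modulo which $\Phi$ has rank one. Then $D_1^2\mid D$, so $|D_1|\le|\Phi|^{3/2}$. Modulo $p\mid D_1$ the admissible residues form one square class. Modulo the other $p\mid D$ they are all the units. In both cases their density is at least $\frac13$. The non-trivial Fourier coefficients, divided by the density, are at most $(|p|^{1/2}-1)^{-1}$ in the first case and $(|p|-1)^{-1}$ in the second.

The ball contains $B\asymp|\Phi|^{9/10}$ polynomials. A frequency $a/b$ with $|a|<|b|$ contributes to the count only if $|a/b|<1/B$, and for given $b$ there are at most $|b|/B$ such non-zero $a$. So the count has a main term of at least $3^{-\omega}B$, with relative error at most
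\[
\frac1B\prod_{p\mid D_1}\Bigl(1+\frac{|p|}{|p|^{1/2}-1}\Bigr)\prod_{p\mid D,\ p\nmid D_1}\Bigl(1+\frac{|p|}{|p|-1}\Bigr)\le\frac{3^\omega|D_1|^{1/2}}B\ll|\Phi|^{-1/10}.\qedhere
\]
\end{proof}

The last lemma is a version of Duke's theorem with polynomial uniformity in the form. Its proof follows the standard route of \cite{CU05,ELMV}. Since $q$ is large, losses of the form $C^n$ are harmless. Here and below $C$ denotes absolute constants.

\begin{lemma}\label{duke}
Let $\eta=10^{-3}$, let $q$ exceed an absolute constant, let $Q$ be definite and let $T$ be large. Suppose that $\Phi$ is primitive and satisfies \emph{(b)} of Theorem \ref{thalt}. Let $x_0\in K^3$ with $|x_0|=T$. Let $\nu$ be admissible and not a constant times a square, with $|\nu-\Phi[x_0]|\le|\Phi|$. Then there is $m\in A^3$ with $\Phi[m]=\nu$ and $|m-x_0|\le T^{1-2\eta}$.
\end{lemma}

\begin{proof}
On $K^3$ we have $|\Phi[x]|\asymp|\Phi||x|^2$. Moreover $|D|\le T^{3\eta}$ and $T^2\ll|\nu|\ll T^{2+\eta}$. Let $\mathbb A$ be the adele ring of $F$, and let $G=\mathrm{SO}(\Phi)$. This is the projective unit group of a quaternion algebra ramified at $\infty$. Put $U=\prod_vU_v$, where $U_v$ is the stabilizer of $A_v^3$ for finite $v$, and $U_\infty=\{g:|g-1|\le T^{-2\eta}\}$.

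\emph{Reduction to toric periods.} For every finite $v$ there is a primitive $x_v\in A_v^3$ with $\Phi[x_v]=\nu$. For $v\mid D$ this is Hensel's lemma, and for $v\nmid D$ the lattice contains a hyperbolic plane. Rescaling $x_0$ gives $x_\infty$ with $\Phi[x_\infty]=\nu$ and $|x_\infty-x_0|<1$. By the theorems of Hasse--Minkowski and Witt there are $y\in F^3$ and $g\in G(\mathbb A)$ with $g_vx_v=y$ for all $v$, if we take $x_v=y$ for almost all $v$.

The stabilizer of $y$ is the torus $\mathbf T=F'^\times/F^\times$, where $F'=F(\sqrt{-\nu D})$. Let $\chi$ be the quadratic character of $F'/F$. It suffices to show that $\mathbf T(\mathbb A)g$ meets $G(F)U$. For if $\gamma zg\in U$ with $\gamma\in G(F)$ and $z\in\mathbf T(\mathbb A)$, then $m=\gamma y$ lies in $U_vx_v$ for all $v$.

Let $h$ be the number of double cosets in $G(F)\backslash G(\mathbb A)/U$. Every class in the genus of $\Phi$ has a reduced Gram matrix \cite{Ge03}, whose entries have absolute value at most $|D|$. So there are $\ll|D|^6$ classes. The elements of $G(K)$ have bounded entries, so $[G(K):U_\infty]\ll T^{18\eta}$. Hence $h\ll T^{36\eta}$.

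We use probability measures on the adelic quotients. Since $G(F)\cap U=\{1\}$, the double coset of the identity has maximal measure, which is at least $1/h$. Expand its normalized indicator function in an orthonormal basis of $U$-invariant automorphic forms $\varphi$ which are pure tensors. Its integral over the torus orbit is
\[
1+\sum_{\varphi\ne1}\overline{\varphi(1)}\,\mathcal W(\varphi),\qquad\mathcal W(\varphi)=\int_{\mathbf T(F)\backslash\mathbf T(\mathbb A)}\varphi(zg)\,dz .
\]
Here $\sum|\varphi(1)|^2\le h$, so $\sum|\varphi(1)|\le h$. We must show that $\mathcal W(\varphi)=o(1/h)$ for $\varphi\ne1$.

If $\varphi$ is a quadratic character composed with the reduced norm, then that character is unramified outside $D\infty$. It differs from $\chi$, which ramifies at a prime dividing $\nu$ to an odd power. So $\mathcal W(\varphi)=0$.

\emph{Waldspurger's formula.} Otherwise $\varphi=\otimes\varphi_v$, with unit vectors $\varphi_v$, lies in a representation $\pi$ whose transfer to $\mathrm{PGL}_2$ is cuspidal. Give the image of $\mathcal O_{F'_v}^\times$ in $\mathbf T(F_v)$ measure one, and put
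\[
I_v=\int_{\mathbf T(F_v)}\langle\pi_v(g_v^{-1}zg_v)\varphi_v,\varphi_v\rangle\,dz .
\]
Let $\mathfrak d$ be the discriminant of $F'/F$. With these measures, Waldspurger's formula over function fields \cite{CW19,Qi22} reads
\[
|\mathcal W(\varphi)|^2\asymp|\mathfrak d|^{-1/2}\,\frac{L(\frac12,\pi)L(\frac12,\pi\otimes\chi)}{L(1,\chi)^2L(1,\pi,\mathrm{Ad})}\prod_vc_vI_v ,
\]
where
\[
c_v=\frac{L_v(1,\chi)L_v(1,\pi,\mathrm{Ad})}{\zeta_v(2)L_v(\frac12,\pi)L_v(\frac12,\pi\otimes\chi)} ,
\]
and $c_vI_v=1$ for $v\nmid\nu D\infty$. There are $O(n)$ other places. All $\pi_v$ are tempered, and all these $L$-functions satisfy the Riemann hypothesis \cite{Dr88,La02,De80}. In particular $|c_v|\le C$.

\emph{The places $v\mid D\infty$.} If $\mathbf T(F_v)$ is compact, then $|I_v|\le2$. This includes $v=\infty$. Otherwise $G(F_v)\cong\mathrm{PGL}_2(F_v)$. Let $q_v$ be the size of the residue field and $\varpi$ a uniformizer. For a vertex of the tree with stabilizer $K_v$, the bound of \cite{CHH} for tempered representations states that
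\begin{equation}\label{chh}
|\langle\pi_v(\gamma)\varphi_v,\varphi_v\rangle|\le\dim\langle K_v\varphi_v\rangle\,(1+j)\,q_v^{-j/2},
\end{equation}
where $j$ is the distance by which $\gamma$ moves the vertex.

A maximal $\Phi$-integral lattice containing $A_v^3$ is the orthogonal sum of a hyperbolic plane and a form $\langle c\rangle$ with $\ord_vc\le1$. Multiplying one isotropic basis vector by $c$ gives a lattice $\Lambda$ on which $\Phi/c$ is unimodular. Take $K_v=\mathrm{SO}(\Lambda)$. Since $D\Lambda\subset A_v^3\subset\varpi^{-1}\Lambda$, the principal congruence subgroup of level $\varpi D$ in $K_v$ lies in $U_v$. So the dimension in \eqref{chh} is at most $q_v^{18\ord_vD}$. An element of a split torus moves every vertex by at least its translation length. Summing over this length gives $|I_v|\le Cq_v^{18\ord_vD}$.

\emph{The places $v\mid\nu$.} Here we may identify $U_v$ with $\mathrm{PGL}_2(A_v)$, and $x_v$ with a primitive matrix of trace zero whose square is a unit times $\nu$. Put $a=\lfloor\frac12\ord_v\nu\rfloor$. The elements of $g_v^{-1}\mathbf T(F_v)g_v$ are represented by $\alpha+\beta x_v$ with $(\alpha,\beta)\in A_v^2$ primitive. Such an element moves the base vertex by $j=\ord_v(\alpha^2-\beta^2x_v^2)$.

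If $a\ge1$ and $j\le a$, then $\ord_v\alpha\le a/2$. The element then lies in the image of $1+\varpi^{\lceil a/2\rceil}\mathcal O_{F'_v}$, which has measure at most $2q_v^{-a/2}$. For the other elements we use \eqref{chh} and sum over the translation length as before. In all cases $|I_v|\le C(1+a)^2q_v^{-a/2}$. The squarefree part of $\nu$ divides $\mathfrak d$, so
\[
|\mathfrak d|^{-1/2}\prod_v|c_vI_v|\ll C^n|D|^{18}|\nu|^{-1/4}.
\]

\emph{The $L$-values.} The representation $\pi$ is unramified outside $D\infty$. Comparison with a maximal lattice, as above, shows that its depth is $O(\ord_vD)$ at $v\mid D$. Its depth at $\infty$ is $O(n)$. So the conductors of $\chi$, $\pi$, $\pi\otimes\chi$ and $\mathrm{Ad}\,\pi$ have degree $O(n)$. The first three $L$-functions are products of $O(n)$ factors $1-\alpha q^{-s}$ with $|\alpha|=q^{1/2}$. The same holds for the adjoint $L$-function, apart from a possible denominator which is bounded at $s=1$. So the quotient of $L$-values is at most $C^n$.

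Altogether $h\,|\mathcal W(\varphi)|\ll C^nT^{63\eta-1/4}$. This tends to zero when $q$ is large.
\end{proof}

\end{document}
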